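\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{propo}{Proposition}[section]
\newtheorem{Theorem}{Theorem}[section]
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\varepsilon}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\g}{\mathfrak{g}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\grad}{grad}
\newcommand{\start}{\noindent\textbf{Proof:}\\}
\newcommand{\finish}{\begin{flushright}$\square$\end{flushright}}

\title{Confinement versus Deconfinement\\ of lattice gauge models in $2+1$ dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider lattice Yang--Mills models at positive temperature, on $\Z^d\times\Z/N\Z$ with $d\geq 2$, for a compact connected semisimple gauge group with non-trivial centre. Our main interest is in $d=2$, where infrared bounds fail and where, to our knowledge, deconfinement had been proved only for $SU(2)$. For Wilson's action we prove that the centre symmetry is completely broken when $\beta\geq\max(\beta_0,N^{\kappa})$, with $\kappa=100$ for $d=2$. The Polyakov loop then has long-range order, every central element has its own Gibbs measure, and the interface tension is positive. In particular the $SU(3)$ model in $2+1$ dimensions has a deconfinement transition for every $N$. We also obtain long-range order for the Kogut--Susskind Hamiltonian at high temperature.
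\end{abstract}

\section{Introduction}

Heating a gauge field is expected to free the static charges which it confines. This was predicted by Polyakov \cite{Pol78} and Susskind \cite{Sus79}. On the lattice the inverse temperature is the length $N$ of a periodic time direction, and the order parameter is the Polyakov loop, the holonomy of the field around that direction. The centre of the gauge group acts on Polyakov loops as a global symmetry, and deconfinement is the spontaneous breaking of this symmetry \cite{SveYaf82}. At strong coupling the symmetry is unbroken, by the expansion of Osterwalder and Seiler \cite{OstSei78}. The difficulty is to show that it ever breaks.

In $d\geq3$ space dimensions this was done by Borgs and Seiler \cite{BorSei83}. For $U(n)$ and $SU(n)$ they proved long-range order of the Polyakov loop as soon as the temporal coupling exceeds a constant multiple of $N$. Their tool is an infrared bound, which does not distinguish a discrete centre from a continuous one. It therefore cannot give order in $d=2$, where the Mermin--Wagner theorem applies to $U(n)$.

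\medskip

For $d=2$ the closest result is that of Tomboulis and Yaffe \cite{TomYaf85}. They used a Peierls argument to prove deconfinement for $SU(2)$, in any $d\geq2$, at fixed coupling and spatial lattice spacing and at high enough temperature. In that limit the temporal plaquettes dominate the spatial ones. For $SU(n)$ with $n\geq3$ the transition in $2+1$ dimensions is well established numerically, see e.g.\ \cite{LidTep08}, but we know of no proof. Nor do we know of a proof in $d=2$ for the standard isotropic action at weak coupling. The obstacle there is that the ground states form a continuum: every constant Polyakov loop, central or not, has zero energy.

A way around an obstacle of this kind was found by van Enter and Ruszel \cite{vEnRus09} in their study of time-evolved planar rotors. A two-dimensional rotor model cannot order on its own. When it is coupled to a second layer of spins, however, a small second-order effect can select finitely many of its ground states. Only a discrete symmetry remains, and this can be broken by Reflection Positivity and Georgii's percolation of low-energy clusters \cite{Geo81}. The same spin-flop mechanism was later used for decimations \cite{DAcvEnLeN22} and for random fields \cite{CraRus21}.

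\bigskip

Here we likewise break a discrete symmetry by Reflection Positivity, now for gauge fields. By analogy, the temporal links play the part of the rotors, and the spatial links form the second layer. If the spatial links are set equal to the identity, the temporal ones form chiral models with a continuous $G\times G$ symmetry. We show that the fluctuations of the spatial links select the finitely many central values of the Polyakov loop. Unlike in \cite{vEnRus09}, the second layer is integrated out rather than frozen, so that the selection is due to entropy. The selecting potential is a finite-volume form of the one-loop potential of Gross, Pisarski and Yaffe \cite{GroPisYaf81} and Weiss \cite{Wei81}. The combination of spin-wave entropy with chessboard estimates goes back to Biskup, Chayes and Kivelson \cite{BisChaKiv04}, and our Gaussian approximation in an axial gauge is in the spirit of Chatterjee \cite{Cha16}.

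The second section contains the definitions and a contour lemma. The third recalls why the symmetry is conserved at small $\beta$. In the fourth we prove that it is lost, for every semisimple group with non-trivial centre: first for Wilson's action at large $\beta$ (Theorem \ref{wilson}), then for the Hamiltonian model at high temperature (Theorem \ref{hamil}). The proofs work in all $d\geq2$. In $d\geq 3$ long-range order is known from \cite{BorSei83} with a better threshold, and what we add there is a positive interface tension for general groups.

\section{General framework}

Let $G$ be a compact connected semisimple Lie group, given as a closed subgroup of $U(n)$. Its centre $\cZ$ is finite, and we assume $\cZ\neq\{1\}$. We write $\g$ for the Lie algebra, $D$ for its dimension and $\|\cdot\|$ for the Hilbert--Schmidt norm. Distances refer to this norm, and integrals over $G$ to the normalized Haar measure. Put
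\[
s(U)=\mathrm{Re}\tr(1-U)=\tfrac12\|U-1\|^2 .
\]
Positive constants $c,C$ depend only on $G\subset U(n)$ and on $d\geq 2$. Throughout we fix $\eta\in(0,\frac12)$, smaller than a quarter of the least distance between two central elements. The kernel of $\Ad$ is $\cZ$ and its differential is injective. By compactness,
\begin{equation}\label{ad}
c\dist(h,\cZ)\leq\|\Ad h-1\|\leq C\dist(h,\cZ),\qquad h\in G.
\end{equation}

The spatial lattice will be $\Z^d$, a box, or the torus $(\Z/L\Z)^d$. Let $N\geq1$. For each time $t\in\Z/N\Z$ there is a \textbf{spatial link} $U_e(t)\in G$ on every edge $e=(x,y)$, with $U_{(y,x)}=U_{(x,y)}^{-1}$, and a \textbf{temporal link} $V_x(t)\in G$ at every site. A spatial plaquette variable $U_p$ is the product of the $U_e(t)$ around a unit square. The temporal plaquette $p=(e,t)$ carries
\[
U_p=U_e(t)V_y(t)U_e(t+1)^{-1}V_x(t)^{-1}.
\]
\textbf{Wilson's action} is $S=\beta\sum_p s(U_p)$. It is invariant under the gauge transformations $U_e(t)\mapsto u_x(t)U_e(t)u_y(t)^{-1}$, $V_x(t)\mapsto u_x(t)V_x(t)u_x(t+1)^{-1}$. On the torus we put
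\[
Z_L=\int e^{-S}d\nu,\qquad \mu_L=Z_L^{-1}e^{-S}\nu,
\]
where $\nu$ is the product Haar measure. On $\Z^d$ the model is a finite-range spin system with compact spins, and Gibbs measures are defined by the DLR equations \cite{Geo88}.

The \textbf{Polyakov loop} at $x$ is $P_x=V_x(0)V_x(1)\cdots V_x(N-1)$. For $z\in\cZ$ let $\tau_z$ multiply all the $V_x(0)$ by $z$. This preserves $S$ and $\nu$, and sends $P_x$ to $zP_x$. We call it the \textbf{centre symmetry}.

The \textbf{twisted action} $S^z$ of 't Hooft \cite{tHo79} on the torus is obtained by replacing $s(U_p)$ with $s(zU_p)$ on the plaquettes $p=((x,x+e_1),0)$ with $x_1=0$. We write $Z_L^z=\int e^{-S^z}d\nu$. The twist forces an interface between two phases which differ by $z$. Its tension is the rate of decay of $Z^z_L/Z_L$ in $L^{d-1}$.

\medskip

Let $\ell=L/M$ be an even integer. The \textbf{cells} of side $M$ are the sets $Q_a=Ma+\{0,\dots,M\}^d$, $a\in(\Z/\ell\Z)^d$, with all links and plaquettes above them. Neighbouring cells share a face. Reflection in a hyperplane $x_i\in M\Z$ maps cells to cells. Given the links in the two hyperplanes fixed by such a reflection, the two halves of the torus are independent under $\nu$, and are mirror images in law. Hence $\nu$ is reflection positive, and we can use the chessboard estimate \cite{FroIsrLieSim78}, \cite[Chapter 17]{Geo88}.

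\begin{propo}\label{chess}
Let $\nu$ be a probability measure which is invariant and reflection positive for these reflections. For each $a$ let $f_a\geq0$ be a bounded function of the variables in $Q_a$. Let $f_a^{\otimes}$ be the product of the $\ell^d$ copies of $f_a$, one in each cell, obtained by successive reflections. Then
\[
\int\prod_a f_a\,d\nu\leq\prod_a\Bigl(\int f_a^{\otimes}d\nu\Bigr)^{1/\ell^d}.
\]
\end{propo}

We will also need the Peierls argument, in a form which allows for a twist.

\begin{Lemma}\label{peierls}
Let $\ell\geq4$ and $z\in\cZ$. Suppose that each configuration makes every $a\in(\Z/\ell\Z)^d$ either bad, or good with a label $\zeta(a)\in\cZ$. Suppose that good neighbours satisfy $\zeta(a)=\zeta(a+e_i)$, except that $\zeta(a)=z\zeta(a+e_1)$ when $a_1=\ell-1$. Let $W$ be a measure with
\[
W(\text{all }a\in K\text{ are bad})\leq\e^{|K|}\quad\text{for all }K.
\]
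There is a constant $C_d\geq2$ such that the following holds if $\alpha:=C_d\,\e^{1/(2d)}\leq\frac12$.
\begin{enumerate}
\item If $z=1$, then for all $a,b$ the event that $a$ and $b$ are not both good with the same label has measure at most $3\alpha$.
\item If $z\neq1$, the total mass of $W$ is at most $2d\ell^d\alpha^{\ell^{d-1}}$.
\end{enumerate}
\end{Lemma}
\start
Give bad vertices the label $1$. On the edge from $a$ to $a+e_i$ put $\omega=\zeta(a)^{-1}\zeta(a+e_i)$, multiplied by $z$ if $i=1$ and $a_1=\ell-1$. On the reversed edge put the inverse. Then $\omega$ is closed, that is, its product around every unit square is $1$. Every edge with $\omega\neq1$ has a bad endpoint.

Call two edges adjacent if they lie on a common square. A contour is a connected component of $\{\omega\neq1\}$. For a contour $\gamma$ let $\omega_\gamma$ equal $\omega$ on $\gamma$ and $1$ elsewhere. Each $\omega_\gamma$ is closed, and $\omega=\prod_\gamma\omega_\gamma$. A contour of $k$ edges has at most $2k$ endpoints, of which at least $k/(2d)$ are bad. So a given set of $k$ edges is a contour with measure at most $4^k\e^{k/(2d)}$. The number of connected sets of $k$ edges containing a given edge is at most $C^k$.

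Let $z=1$ and $\zeta(a)\neq\zeta(b)$. Along a fixed path from $a$ to $b$, some $\omega_\gamma$ has a non-trivial product. We claim that this $\gamma$ comes within $\ell^\infty$-distance $2k$ of $a$ or $b$, where $k=|\gamma|$. This is clear if $k\geq\ell/4$. Otherwise $\gamma$ lies in a cube with $k+1$ vertices per side. In each direction there is a straight cycle which misses this cube, so $\omega_\gamma$ has trivial product along every cycle. The complement of the cube is connected, so $a$ or $b$ must lie in the cube. This proves the claim. Summing over $\gamma$, and adding the cases where $a$ or $b$ is bad, gives the bound $\sum_{k\geq1}\alpha^k+2\e\leq3\alpha$.

Let $z\neq1$. The product of $\omega$ along a straight cycle in direction $1$ is $z$, so the product of some $\omega_\gamma$ along it is non-trivial. Being closed, $\omega_\gamma$ has the same product along all $\ell^{d-1}$ parallel cycles. Thus every configuration has a contour with at least $\ell^{d-1}$ edges, and the total mass is at most $d\ell^d\sum_{k\geq\ell^{d-1}}\alpha^k$.
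\finish

\section{Conservation of the centre symmetry}

The following fact is standard, compare \cite{OstSei78}. Together with Theorem \ref{wilson} it shows that there is a phase transition for every $N$.

\begin{propo}
If $\beta<1/(6dn)$, then for every $N$ the Gibbs measure $\mu$ is unique and invariant under the centre symmetry. If $\chi$ is the character of an irreducible representation which is non-trivial on $\cZ$, then $\mu(\chi(P_0)\overline{\chi(P_x)})\to0$ as $|x|\to\infty$.
\end{propo}
\start
A link lies in at most $2d$ plaquettes. Each plaquette contains at most three other links, and its term in $S$ oscillates by at most $2n\beta$. Since $12dn\beta<2$, Dobrushin's condition holds \cite[Proposition 8.8]{Geo88}. The unique Gibbs measure is invariant under each $\tau_z$, so $\mu(\chi(P_0))=0$. It is also tail trivial, so correlations tend to zero.
\finish

\section{Loss of the centre symmetry}

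\subsection{Wilson's action at weak coupling}

Let $\kappa=5(d+2)(d+3)$, so that $\kappa=100$ for $d=2$. Our main result is the following.

\begin{Theorem}\label{wilson}
There is a $\beta_0=\beta_0(G,d,\eta)$ with the following property. For all $N\geq1$ and $\beta\geq\max(\beta_0,N^\kappa)$ there is an integer $L_0$ such that:
\begin{enumerate}
\item For all multiples $L$ of $L_0$ and all sites $x,y$,
\begin{equation}\label{lro}
\mu_L\bigl(\exists z\in\cZ:\ \|P_x-z\|\leq\eta,\ \|P_y-z\|\leq\eta\bigr)\geq1-\eta .
\end{equation}
\item There are $|\cZ|$ mutually singular translation-ergodic Gibbs measures $\mu^z=\tau_z\mu^1$, $z\in\cZ$, with $\mu^z(\|P_0-z\|\leq\eta)\geq1-\eta$.
\item For all multiples $L$ of $L_0$ and all central $z\neq1$ we have $Z_L^z/Z_L\leq\exp(-L^{d-1})$.
\end{enumerate}
\end{Theorem}

For $G=SU(n)$, \eqref{lro} gives $n^{-2}\mu_L(\tr P_x\,\overline{\tr P_y})\geq1-4\eta$. The free energy of a static quark--antiquark pair thus stays bounded at all distances.

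\medskip

\start
The proof has three steps. We first compute, in the Gaussian approximation, the potential which the fluctuating links in a box exert on the Polyakov loop. We then show that the approximation is accurate in boxes whose side is a small power of $\beta$. Finally we note that the gain from the potential is of the order of the volume of a box, while decoupling the boxes costs only their surface times $\log\beta$. The chessboard estimate turns this into a Peierls bound.

We fix the scales
\[
M=\lceil\beta^{1/(5d+15)}\rceil,\quad m=M-1,\quad L_0=2Mm,\quad E=M^{d+2},\quad \delta=\sqrt{2E/\beta}.
\]
We take $\beta_0$, and hence $M$, large. The hypothesis on $\beta$ gives
\begin{equation}\label{scales}
N\leq M^{1/(d+2)},\qquad \beta\leq M^{5d+15},\qquad \delta\leq CM^{-2d-13/2}.
\end{equation}
In any region whose action is at most $E$, all plaquettes satisfy $\|U_p-1\|\leq\delta$.

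\medskip

Let $B=\{0,\dots,m\}^d$. Let $S_B$ be the action of the plaquettes above $B$, and $Z_B=\int e^{-S_B}d\nu$. Let $\cT$ be the spanning tree of $B$ formed by the edges $(x,x+e_i)$ with $x_{i+1}=\dots=x_d=0$. The spatial links above $\cT$, together with $V_0(0),\dots,V_0(N-2)$, form a spanning tree of $B\times\Z/N\Z$. In the integral of a gauge-invariant function we may therefore set all of them equal to $1$. Then $h:=V_0(N-1)$ is the Polyakov loop $P_0$.

For fixed $h$ define
\[
Y_x(t)=V_x(t)\ \ (t\leq N-2),\qquad Y_x(N-1)=V_x(N-1)h^{-1},\qquad U_e(N)=hU_e(0)h^{-1}.
\]
From now on $t$ runs over the integers $0,\dots,N-1$. We have $Y_0(t)=1$, and every temporal plaquette takes the form
\[
U_p=U_e(t)Y_y(t)U_e(t+1)^{-1}Y_x(t)^{-1}.
\]
The \textbf{free variables} are the $U_e(t)$ with $e\notin\cT$ and the $Y_x(t)$ with $x\neq0$. They are independent and Haar distributed, and their number is $k_B\leq CM^{d+1}$. Let $Z_B(h)$ be the integral of $e^{-S_B}$ over the free variables, so that $Z_B=\int Z_B(h)\,dh$.

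Write $U_e(t)=e^{A_e(t)}$ and $Y_x(t)=e^{\phi_x(t)}$. Here $A$ vanishes on $\cT$, $\phi_0=0$ and $A(N)=(\Ad h)A(0)$. Denote the free components by $\xi\in\g^{k_B}$, and the part of $U_p-1$ which is linear in $\xi$ by $F_p$. The quadratic part of $S_B/\beta$ is
\[
q_h(\xi)=\frac12\sum_p\|F_p\|^2=\frac12\sum_{t=0}^{N-1}\Bigl(\|\curl A(t)\|^2+\|A(t)-A(t+1)+\grad\phi(t)\|^2\Bigr),
\]
where $\curl$ and $\grad$ are the lattice operators of $B$.

\begin{Lemma}\label{axial}
If $\|U_p-1\|\leq\delta$ for all $p$, then every free variable is within $dm\delta$ of $1$. If $\|F_p\|\leq\delta$ for all $p$, then every component of $\xi$ has norm at most $dm\delta$.
\end{Lemma}
\start
For $(x,y)\in\cT$ the temporal plaquette is $Y_y(t)Y_x(t)^{-1}$. Every site is joined to $0$ by at most $dm$ edges of $\cT$, which bounds the $Y_x(t)$. Let $e=(x,x+e_i)\notin\cT$, and let $j>i$ be the largest index with $x_j>0$. The square between $e$ and $e-e_j$ has its other two edges in $\cT$. Hence $\|U_e(t)-U_{e-e_j}(t)\|\leq\delta$. After at most $dm$ such steps we reach an edge of $\cT$. The linear statement is proved in the same way.
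\finish

In particular $q_h$ is positive definite. The next lemma exhibits the anisotropy which selects the centre.

\begin{Lemma}\label{gauss}
We have $\int e^{-\beta q_h(\xi)}d\xi=\Gamma e^{-\Phi(h)}$, where $\Gamma$ does not depend on $h$ and
\begin{equation}\label{pot}
c\,(m/N)^d\dist(h,\cZ)^2\leq\Phi(h)\leq Cm^{d+2}\dist(h,\cZ)^2 .
\end{equation}
\end{Lemma}
\start
Let $\Pi$ be the orthogonal projection of the $1$-forms on $B$ onto the orthogonal complement of the gradients. As $\phi(t)$ varies, $\grad\phi(t)$ runs through all gradients exactly once. Integrating over $\phi$ therefore produces a constant, and replaces the last term of $q_h$ by $\|\Pi A(t)-\Pi A(t+1)\|^2$. Also $\curl A=\curl\Pi A$. The map $\Pi$ is an isomorphism from the forms vanishing on $\cT$ onto its range, and it commutes with $\Ad h$. Up to a factor independent of $h$, we are left with the Gaussian integral over $b(t)=\Pi A(t)$ for the form
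\begin{equation}\label{transverse}
\frac\beta2\sum_{t=0}^{N-1}\bigl(\|\curl b(t)\|^2+\|b(t)-b(t+1)\|^2\bigr),\qquad b(N)=(\Ad h)\,b(0).
\end{equation}

We diagonalize $\|\curl b\|^2$ on the range of $\Pi$. The Laplacian of the path $\{0,\dots,m\}$ has an orthonormal eigenbasis $u_0,\dots,u_m$, with eigenvalues $\sigma_k^2$, where $\sigma_k=2\sin\frac{\pi k}{2m+2}$. The functions $v_k=\sigma_k^{-1}\grad u_k$, $1\leq k\leq m$, form an orthonormal basis on the edges of the path. For $k\in\{0,\dots,m\}^d$ and $k_i\neq0$, let $w_{k,i}$ be the $1$-form in direction $i$ obtained from $u_{k_1}\otimes\dots\otimes u_{k_d}$ by replacing $u_{k_i}$ with $v_{k_i}$. These forms are an orthonormal basis, and the curls of forms with different $k$ are orthogonal. For fixed $k$ the gradients are the multiples of $\sum_i\sigma_{k_i}w_{k,i}$, and
\[
\Bigl\|\curl\sum_i a_iw_{k,i}\Bigr\|^2=\sum_{i<j}(\sigma_{k_i}a_j-\sigma_{k_j}a_i)^2=\sum_i\sigma_{k_i}^2\sum_ia_i^2-\Bigl(\sum_i\sigma_{k_i}a_i\Bigr)^2 .
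\]
So each $k$ with $r\geq2$ non-zero entries contributes the eigenvalue $\sum_i\sigma_{k_i}^2$, with multiplicity $r-1$. List these eigenvalues as $\lambda_j$, and define $\omega_j>0$ by $2\cosh\omega_j=2+\lambda_j$.

Let $e^{i\theta_1},\dots,e^{i\theta_D}$ be the eigenvalues of $\Ad h$. After complexification, the pair $(\lambda_j,\theta_a)$ contributes to the determinant of \eqref{transverse}, apart from a power of $\beta$, the factor
\[
\prod_{l=0}^{N-1}\Bigl(\lambda_j+2-2\cos\frac{\theta_a+2\pi l}{N}\Bigr)=2\cosh N\omega_j-2\cos\theta_a .
\]
Dividing by the value at $h=1$, we find
\[
\Phi(h)=\frac12\sum_j\sum_{a=1}^D\log\Bigl(1+\frac{1-\cos\theta_a}{\cosh N\omega_j-1}\Bigr).
\]
All terms are non-negative, and $\sum_a(1-\cos\theta_a)=\frac12\|\Ad h-1\|^2$.

For the lower bound we keep only those $k$ with $1\leq k_i\leq m/N$ for all $i$. There are at least $(m/2N)^d$ of them. They have $\omega_j^2\leq\lambda_j\leq d\pi^2/N^2$, and hence $\cosh N\omega_j-1\leq C$. For the upper bound we use that there are at most $Cm^d$ eigenvalues, and that $\cosh N\omega_j-1\geq\lambda_j/2\geq cm^{-2}$. Now \eqref{pot} follows from \eqref{ad}.
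\finish

We return to the non-linear model. Let $\mathcal R$ be the gauge-invariant event that $S_B\leq E$ and $\dist(P_0,\cZ)>\eta/2$.

\begin{Lemma}\label{box}
For $\beta_0$ large enough,
\[
\int_{\mathcal R}e^{-S_B}d\nu\leq Z_B\,M^C\exp\bigl(-c\eta^2(m/N)^d\bigr).
\]
\end{Lemma}
\start
Put $\rho=2dm\delta\leq CM^{-2d-11/2}$. Let $\Omega$ be the set of $\xi$ all of whose components have norm at most $\rho$. Since $\rho$ is small, the exponential map is injective on $\Omega$. By Lemma \ref{axial} its image contains all configurations with $S_B\leq E$. Let $I(h)$ be the integral of $e^{-S_B}$ over this image.

On $\Omega$ we have $\|F_p\|\leq4\rho$ and $\|U_p-1-F_p\|\leq C\rho^2$, uniformly in $h$, because $\Ad h$ is an isometry. Using \eqref{scales},
\[
|S_B-\beta q_h|\leq C\beta\rho^3M^{d+1}\leq CM^{-1/2}.
\]
The density of the Haar measure in the coordinates $\xi$ is a constant $J$ times $(1+O(\rho))^{k_B}=1+O(M^{-1})$. Therefore
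\[
\frac J2\int_\Omega e^{-\beta q_h}d\xi\leq I(h)\leq2J\int_\Omega e^{-\beta q_h}d\xi .
\]
Under the normalized Gaussian weight, $\beta q_h$ has mean $k_BD/2\leq E/2$. So $\beta q_h\leq E$ with probability at least $\frac12$. On this event $\|F_p\|\leq\delta$ for all $p$, and then $\xi\in\Omega$ by Lemma \ref{axial}. With Lemma \ref{gauss} we obtain
\[
\tfrac14J\Gamma e^{-\Phi(h)}\leq I(h)\leq2J\Gamma e^{-\Phi(h)}.
\]
The integral over $\mathcal R$ is thus at most $2J\Gamma\exp(-c\eta^2(m/N)^d)$, by \eqref{pot}. On the other hand $Z_B\geq\int I(h)\,dh$. On the set $\|h-1\|\leq m^{-(d+2)/2}$ we have $\Phi\leq C$, and this set has Haar measure at least $M^{-C}$. Hence $Z_B\geq J\Gamma M^{-C}$, and the lemma follows.
\finish

Now let $L$ be a multiple of $L_0$, and consider the $\ell^d$ cells of side $M$. Let $S_a$ be the action of all plaquettes of $Q_a$. Let $S_a'\leq S_a$ be the same sum with each plaquette divided by the number of cells containing it. Then $S=\sum_aS_a'\geq2^{-d}\sum_aS_a$. We call the cell $Q_a$
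\begin{itemize}
\item \textbf{hot} if $S_a>E$,
\item \textbf{tilted} if $S_a\leq E$ and $\dist(P_x,\cZ)>\eta/2$ for all $x\in Q_a$,
\item \textbf{good} with label $\zeta\in\cZ$ if $S_a\leq E$ and $\|P_x-\zeta\|\leq\eta$ for all $x\in Q_a$.
\end{itemize}
These events are invariant under the reflections of the cell. A cell which is not good is called \textbf{bad}.

A bad cell is hot or tilted. Indeed, suppose that $S_a\leq E$, and let $e=(x,y)$ be an edge of $Q_a$. Multiplying the relations $\|U_e(t)V_y(t)U_e(t+1)^{-1}-V_x(t)\|\leq\delta$ over $t$ gives
\[
\|U_e(0)P_yU_e(0)^{-1}-P_x\|\leq N\delta .
\]
For central $\zeta$, the function $x\mapsto\|P_x-\zeta\|$ therefore oscillates over $Q_a$ by at most $dMN\delta\leq\eta/2$. So a cell which is neither hot nor tilted is good.

To include the twist, let $\sigma_z$ multiply $V_x(0)$ by $z^{-1}$ at the sites with $x_1=0$. Then $S^z$ is obtained from $\sum_aS'_a$ by replacing $S_a'$ with $S_a'\circ\sigma_z$ for the cells with $a_1=0$. For these cells we also apply $\sigma_z$ before deciding whether they are hot, tilted or good. Neighbouring cells share sites, so the labels of good cells obey the rule in Lemma \ref{peierls}. Put $W^z=Z_L^{-1}e^{-S^z}\nu$, and note that $W^1=\mu_L$.

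\begin{propo}\label{cells}
For $\beta_0$ large enough, all $z\in\cZ$ and all sets $K$ of cells,
\[
W^z(\text{all cells of }K\text{ are bad})\leq\e^{|K|},\qquad\e=\exp(-6dM^{d-1}).
\]
\end{propo}
\start
We first bound $Z_L$ from below. Restricting all links above $B$ to lie within $\beta^{-1/2}$ of $1$ shows that
\[
1\geq Z_B\geq\exp(-Cm^dN\log\beta).
\]
Since $L/m$ is even, we can apply Proposition \ref{chess} to cells of side $m$. Take $f=e^{-S'}\geq e^{-S_B}$ in the cell $B$, with $S'$ defined as above for this tiling, and $f=1$ in all other cells. This gives $Z_B\leq Z_L^{(m/L)^d}$. As $(M/m)^d\leq1+C/m$, it follows that
\begin{equation}\label{lower}
Z_L^{1/\ell^d}\geq Z_B^{(M/m)^d}\geq Z_B\exp(-Cm^{d-1}N\log\beta).
\end{equation}

Next we apply Proposition \ref{chess} to cells of side $M$. For $a\notin K$ take $f_a=e^{-S_a'}$. For $a\in K$ multiply this by the indicator that $Q_a$ is hot, or by the indicator that it is tilted, and sum over these choices. If $a_1=0$, compose $f_a$ with $\sigma_z$.

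This composition does not change $\int f_a^\otimes d\nu$. Indeed, the reflected copies of the face $x_1=0$ fill the hyperplanes $x_1\in2M\Z$. Every copy of $f_a\circ\sigma_z$ sees the links $V_x(0)$ on these hyperplanes multiplied by the same factor $z^{-1}$. A change of variables removes this factor. The probability in the proposition is therefore at most $(\e_1+\e_2)^{|K|}$, where
\[
\e_1=\mu_L(\text{all cells are hot})^{1/\ell^d},\qquad\e_2=\mu_L(\text{all cells are tilted})^{1/\ell^d}.
\]

If all cells are hot, then $S\geq2^{-d}E\ell^d$. By \eqref{lower} and \eqref{scales},
\[
\e_1\leq\exp\bigl(-2^{-d}M^{d+2}+CM^dN\log\beta\bigr)\leq\e/2 .
\]
If all cells are tilted, then each of the disjoint boxes $Ma+B$ satisfies the translate of $\mathcal R$. Dropping all plaquettes outside these boxes increases $e^{-S}$ and makes the boxes independent. By Lemma \ref{box} and \eqref{lower},
\[
\e_2\leq M^C\exp\Bigl(-m^{d-1}N\bigl[\,c\eta^2mN^{-d-1}-C\log\beta\,\bigr]\Bigr).
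\]
By \eqref{scales} we have $mN^{-d-1}\geq\frac12M^{1/(d+2)}$ and $\log\beta\leq C\log M$. So the square bracket tends to infinity like a power of $M$, uniformly in $N$, and $\e_2\leq\e/2$.
\finish

We can now finish the proof of the theorem. For large $M$, Lemma \ref{peierls} applies with
\[
\alpha=C_d\,e^{-3M^{d-1}}\leq\min\bigl(e^{-2M^{d-1}},\eta/3\bigr).
\]
Its first part, for cells containing $x$ and $y$, gives \eqref{lro}. For $z\neq1$ the total mass of $W^z$ is $Z_L^z/Z_L$. The second part of the lemma bounds it by $2d\ell^d\exp(-2L^{d-1})\leq\exp(-L^{d-1})$. This is the third statement.

For the second statement let $\mu$ be a weak limit point of the $\mu_L$. It is a translation-invariant Gibbs measure. It satisfies \eqref{lro}, because the event there is closed. Decompose $\mu$ into ergodic components $\mu'$, which are Gibbs measures \cite[Theorem 14.17]{Geo88}, and put $p_z(\mu')=\mu'(\|P_0-z\|\leq\eta)$. Average \eqref{lro} over $y$ in a large box. By the ergodic theorem, the mean of $\sum_zp_z(\mu')^2$ over the components is at least $1-\eta$. Since $\sum_zp_z\leq1$, some component has $p_z\geq1-\eta$ for some $z$. Call its image under $\tau_z^{-1}$ the measure $\mu^1$. The measures $\tau_z\mu^1$, $z\in\cZ$, are distinct because $\eta<\frac12$. They are ergodic, and hence mutually singular.
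\finish

\subsection{The Hamiltonian model at high temperature}

The predictions of \cite{Pol78,Sus79} concerned the Kogut--Susskind Hamiltonian \cite{KogSus75}, in which time is continuous. On the spatial torus it acts on functions of the spatial links by
\[
H=-g^2\sum_e\Delta_e+g^{-2}\sum_ps(U_p).
\]
Here $\Delta$ is the Laplacian of $G$, and $p$ runs over the spatial plaquettes. Let $\mathcal U(P)$ be the operator of the gauge transformation $U_{(x,y)}\mapsto P_x^{-1}U_{(x,y)}P_y$. At temperature $T$ the Polyakov loops have the distribution
\[
\mu_L(dP)=Z_L^{-1}\,\mathrm{Tr}\bigl(\mathcal U(P)e^{-H/T}\bigr)\prod_xdP_x .
\]
The entropy which favours the centre is now large on the scale of a single cell, so no Gaussian calculation is needed. For $SU(2)$ the following result is essentially that of \cite{TomYaf85}.

\begin{Theorem}\label{hamil}
There are $T_0$ and $L_1$, depending only on $G$, $d$ and $\eta$, such that \eqref{lro} holds for this measure whenever $T\geq T_0\max(g^2,g^{-2})$ and $L\geq L_1$ is even.
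\end{Theorem}
\start
Put $t=g^2/T\leq1/T_0$, with $T_0\geq1$. Let $k_t$ be the kernel of $e^{t\Delta}$. It satisfies the Gaussian bounds \cite{LiYau86}
\begin{equation}\label{heat}
ct^{-D/2}e^{-C\|h-1\|^2/t}\leq k_t(h)\leq Ct^{-D/2}e^{-c\|h-1\|^2/t},\qquad 0<t\leq1 .
\end{equation}
By the Feynman--Kac formula, $\mu_L$ is the marginal of a positive measure on the $P_x$ and on paths, one for each edge. The path on $e=(x,y)$ is a Brownian bridge from a Haar-distributed $U_e$ to $P_x^{-1}U_eP_y$. It has the total mass $w(P_x,P_y)$, where
\[
w(P,P')=\int k_t(U^{-1}P^{-1}UP')\,dU .
\]
The paths are further weighted by the exponential of minus the time integral of $g^{-2}\sum_ps(U_p)$. As $g^2T\geq1$, this weight lies between $e^{-CL^d}$ and $1$. Given the variables in the hyperplanes of a reflection through sites, the two halves are independent mirror images. So Proposition \ref{chess} applies to this measure, with $M=1$.

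The function $w$ is symmetric, and we have $\int w(P,P')\,dP'=1$ and $w\leq Ct^{-D/2}$. Restricting all $P_x$ to lie within $\sqrt t$ of $1$, we get from \eqref{heat}
\begin{equation}\label{lowerH}
Z_L\geq\bigl(c\,t^{-(d-1)D/2}\bigr)^{L^d}.
\end{equation}
We claim that
\begin{equation}\label{orbit}
w(P,P')\leq C\eta^{-1}t^{-D/2}\sqrt t\qquad\text{if }\dist(P,\cZ)>\eta .
\end{equation}
By \eqref{ad} there is a unit vector $X\in\g$ with $v:=\|[X,P]\|\geq c\eta$. The curve $\gamma(u)=e^{-uX}Pe^{uX}$ has speed $v$, and $\|\gamma''\|\leq2v$. Hence $\|\gamma(u)-\gamma(u')\|\geq\frac v2|u-u'|$ on $[0,\frac14]$. Substitute $e^{uX}U$ for $U$ in the definition of $w$, and average over $u\in[0,\frac14]$. By \eqref{heat},
\[
w(P,P')\leq Ct^{-D/2}\int dU\int_0^{1/4}e^{-c\|\gamma(u)-UP'U^{-1}\|^2/t}\,du .
\]
If $u_0$ minimizes the norm in the exponent, that norm is at least $\frac12\|\gamma(u)-\gamma(u_0)\|\geq\frac v4|u-u_0|$. The inner integral is thus at most $C\sqrt t/v$, which proves \eqref{orbit}.

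Call a unit cell good with label $\zeta$ if $\|P_x-\zeta\|\leq\eta$ at all its corners. A bad cell has either a corner with $\dist(P_x,\cZ)>\eta$, or an edge whose endpoints are within $\eta$ of two different central elements. We estimate the chessboard weight of each of these finitely many events.

The reflections of a corner fill a coset $\Sigma$ of $(2\Z)^d$. The complement of $\Sigma$ is connected, so the torus has a spanning tree in which every site of $\Sigma$ is a leaf. There are $(d-1)L^d+1$ edges outside this tree. On one such edge at each site of $\Sigma$ we use \eqref{orbit}, and on the others we use $w\leq Ct^{-D/2}$. The tree edges then integrate to $1$. Dividing by \eqref{lowerH} and taking the $L^d$-th root gives a weight of at most
\[
C\eta^{-1}\,t^{\,2^{-d-1}-D/(2L^d)}\leq C\eta^{-1}\,t^{\,2^{-d-2}},\qquad\text{if }L^d\geq2^{d+1}D .
\]
The reflections of an edge are $2^{1-d}L^d$ edges. If the endpoints of an edge are within $\eta$ of different central elements, then $w\leq Ct^{-D/2}e^{-c/t}$ by \eqref{heat}. Using $w\leq Ct^{-D/2}$ on all other edges, we get a weight of at most $Ct^{-D/2}e^{-c/t}$.

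The sum $\e$ of all these weights tends to $0$ as $T_0\to\infty$. By Proposition \ref{chess}, the cells of any set $K$ are all bad with probability at most $\e^{|K|}$. The first part of Lemma \ref{peierls} now gives \eqref{lro}.
\finish

\section{Comments and possible generalizations}

In $d=2$ the assumption that the centre is finite cannot be dropped. For $U(n)$ the potential $\Phi$ is constant along the central circle, and the Mermin--Wagner theorem forbids the breaking of this continuous symmetry. This is the same distinction between continuous and discrete symmetry as in the spin-flop transition of \cite{vEnRus09}.

The main limitation of Theorem \ref{wilson} is the exponent $\kappa$, which we have not tried to optimize. In $2+1$ dimensions the critical value of $\beta$ is expected to grow linearly in $N$, corresponding to a finite critical temperature in the continuum limit. We prove only a polynomial upper bound, and our results say nothing about that limit. The potential is of order $N^{-2}$ per spatial site, while the anharmonic corrections to the free energy are of order $N/\beta$ per spatial site. A linear bound would therefore require cancellations between these corrections for different values of the Polyakov loop, and presumably a multiscale analysis.

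We also do not show that the measures $\mu^z$ are the only ergodic Gibbs measures, nor do we determine the order of the transition. For $SU(3)$ in $d=2$ it is expected to be in the universality class of the three-state Potts model \cite{SveYaf82}. Finally, our constants depend on the group. It would be interesting to have a threshold for $SU(n)$ which is uniform in $n$ at fixed $\beta/n$.

\end{document}
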